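\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Trigonometric $R$-matrices come from quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite dimensional representation of a quantum affine algebra gives a solution of the Yang--Baxter equation with spectral parameter. We prove a converse. Let $R(z)$ be any power series solution such that $R(0)$ is diagonal and generic; it is enough that its entries are positive, or are powers of a number which is not a root of unity. Then, up to a diagonal twist, $R(z)$ is the universal $R$-matrix of a product of quantum groups of finite and affine type, times a factor which commutes with their action on each copy of the representation. This solves the Baxterisation problem for $U_q(\fg)$ when $q$ is not a root of unity: the Baxterisations of a module come from its extensions to affine Dynkin diagrams. For the exceptional Lie algebras we list the irreducible modules which can be Baxterised (for $E_8$ there are none), and we show that the $R$-matrix of Westbury and Zinn-Justin is essentially the only one on $L\oplus I$.
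\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Quantum affine algebras were introduced in order to produce solutions of the Yang--Baxter equation. Here we go in the other direction, starting from a solution and recovering the algebra. We describe in turn the general theorem, its application to Baxterisation, and its consequences for the exceptional series.

\subsection{The Yang--Baxter equation}
Let $V$ be a finite dimensional complex vector space. By an \emph{$R$-matrix} we mean a power series $R(z)=\sum_{n\ge0}R_nz^n$ with coefficients in $\End(V\otimes V)$, such that $R_0$ is invertible and
\begin{equation}\label{eq:YB}
R_{12}(z)R_{13}(zw)R_{23}(w)=R_{23}(w)R_{13}(zw)R_{12}(z).
\end{equation}
We call $R_0$ the \emph{limit}. Any trigonometric solution which is finite and invertible at $z=0$ is an example. If $P$ is the flip and $\check R=PR$, then \eqref{eq:YB} is equivalent to
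\begin{equation}\label{eq:YBbraid}
\check R_{23}(z)\check R_{12}(zw)\check R_{23}(w)=\check R_{12}(w)\check R_{23}(zw)\check R_{12}(z).
\end{equation}

Every finite dimensional representation of a quantum affine algebra gives an $R$-matrix \cite{Ji1,Dr2}, and in the principal gradation its limit is diagonal. One would like to know that there are no others. For the classical Yang--Baxter equation this is part of the theorem of Belavin and Drinfeld \cite{BD}, in which the affine Dynkin diagrams emerge from the equation itself. For rational solutions whose first order term is the Casimir tensor, the corresponding statement about Yangians is due to Drinfeld \cite{Dr1}. We know of no such result for trigonometric solutions of the quantum equation at a fixed value of $q$.

Suppose that $R_0(e_a\otimes e_b)=\chi_{ab}\,e_a\otimes e_b$ for some basis $(e_a)$ of $V$. We say that this limit is \emph{generic} if the numbers $\chi_{aa}$ and $\chi_{ab}\chi_{ba}$ generate a torsion-free subgroup of $\bC^\times$. Our main result (Theorem~\ref{thm:main} with Lemma~\ref{lem:twist}) is that, after a diagonal twist, an $R$-matrix with a generic diagonal limit has the following structure.
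\begin{itemize}
\item $V$ is a representation of a product of quantum groups, each of finite or affine type. Twisted affine types are included.
\item $R(z)$ is the universal $R$-matrix of this product, in some gradation, times an $R$-matrix $N(z)$ with $N(0)=1$ which commutes with the action on each copy of $V$.
\item The diagram, the representation, the gradation and $N(z)$ are determined by $R(z)$.
\end{itemize}
We assume no symmetry, unitarity or rationality. When the representation is simple, $N(z)$ is a scalar. If moreover all the factors are affine, rationality and unitarity follow up to a scalar.

\subsubsection{The six vertex model}
Take $V=\bC^2$, with Boltzmann weights
\[
a=1,\qquad b=\frac{q(1-z^2)}{1-q^2z^2},\qquad c=\frac{(1-q^2)z}{1-q^2z^2}.
\]
Then $R(z)R_0^{-1}=1+z(q^{-1}-q)(e_{12}\otimes e_{21}+e_{21}\otimes e_{12})+O(z^2)$. The two terms of order $z$ are $E_1\otimes F_1$ and $E_0\otimes F_0$, one for each node of $A_1^{(1)}$. In general the nodes appear at different orders in $z$. They are found by comparing $R(z)$ with the universal $R$-matrix of the nodes already found.

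\subsubsection{Scope}
Genericity excludes roots of unity and fermions; the Perk--Schultz solutions, for example, come from superalgebras. Elliptic solutions, and solutions with a pole at $z=0$, are not treated. We do not classify the factors $N(z)$. They do occur: $\exp(zX\otimes X)$ is an $R$-matrix for every operator $X$.

\subsubsection{Earlier work}
The closest result we know is by Fr\o nsdal \cite{Fr}. He considers a universal $R$-matrix which is assumed to be a series in given generators $e_{\pm\alpha}$, and derives their commutation relations from the Yang--Baxter equation. Khoroshkin and Tolstoy \cite{KT} prove uniqueness of the universal $R$-matrix of a given quantum group. Quantum groups have been recognised from diagonal or triangular constant braidings in \cite{Ro,AS,Uf}. The idea of adjoining Chevalley generators degree by degree is used for Hall algebras in \cite{SV}. In our setting neither the generators nor the Cartan matrix are given, and the higher coefficients of $R(z)$ are arbitrary.

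\subsection{Baxterisation}
Jones \cite{Jo} gave the name Baxterisation to the problem of finding the $R$-matrices with a given braid matrix as their limit. The basic case is the braiding on a module $V$ of a quantised enveloping algebra $U_q(\fg)$. If $V$ extends to a quantum affine algebra then the braiding can be Baxterised, and many examples have been worked out in this way \cite{ZGB,DGZ}.

We show that for $q$ not a root of unity there is no other way (Theorem~\ref{thm:bax}). For simple $\fg$, a non-trivial Baxterisation of $V$ determines an extension of $V$ to an affine diagram with one more node, and is the universal $R$-matrix of that extension up to a factor $N(z)$. The same answer holds if the braiding is realised by another fibre functor, as for the Cremmer--Gervais matrices (Proposition~\ref{prop:fibre}).

\subsection{The exceptional series}
Let $L$ be the quantised adjoint representation and $I$ the trivial one. Westbury and Zinn-Justin \cite{WZ} construct an $R$-matrix on $L\oplus I$, uniformly along the exceptional series, by a calculation in diagram algebras. They add $I$ because $L$ does not extend to the untwisted affine algebra. They expect their solution to specialise to the universal $R$-matrix, and note that this can be checked by explicit computation \cite[\S8.9]{WZ}.

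For $G_2$, $F_4$, $E_6$, $E_7$, $E_8$ we prove that $L$ has no non-trivial Baxterisation at all and that $L\oplus I$ has essentially one. This identifies their solution without computation. We also find all irreducible modules of these five types which can be Baxterised. Whether the algebras of \cite{WZ} belong to a one parameter category is a separate question, for which see \cite{MST,We1,We2}; nothing here depends on it.

\subsection{Plan of the paper}
In \S\ref{sec:background} we put a generic diagonal limit in normal form and recall the quasi-$R$-matrix.

In \S\ref{sec:systems} we show that operators on $V$ which satisfy the commutator relations of a quantum group generate one of finite or affine type.

In \S\ref{sec:YB} we state and prove the main theorem.

In \S\ref{sec:bax} we solve the Baxterisation problem.

Finally, in \S\ref{sec:exc}, we specialise to the exceptional Lie algebras.

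\section{Background}\label{sec:background}
Write $r\in\End(V)\otimes\End(V)$ as $\sum_a X_a\otimes Y_a$ with as few terms as possible, so that both families are linearly independent. The elements of the span of the $X_a$ are the \emph{first legs} of $r$, and those of the span of the $Y_a$ are the \emph{second legs}. The legs of a series are the legs of its coefficients.

\subsection{Weights}
\begin{defn}
A \emph{weighted space} consists of a $\bQ$-subspace $A\subset\bC$ on which $\exp$ is injective, a lattice $\Lambda$ with a symmetric bi-additive form $\Lambda\times\Lambda\to A$ with zero radical, and a finite dimensional graded space $V=\bigoplus_{\mu\in\Lambda}V_\mu$ whose weights generate $\Lambda$.
\end{defn}
The group $\exp(A)$ contains no root of unity other than $1$. An operator has \emph{weight} $\beta$ if it maps each $V_\mu$ to $V_{\mu+\beta}$. Let $K_\alpha$ act on $V_\mu$ by $e^{(\alpha,\mu)}$, and let $\kappa$ act on $V_\mu\otimes V_\nu$ by $e^{-(\mu,\nu)}$.

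\begin{lemma}\label{lem:twist}
Let $R(z)$ be an $R$-matrix with a generic diagonal limit. There is an invertible diagonal operator $f$ on $V\otimes V$, and a structure of weighted space on $V$, such that $f_{21}R(z)f^{-1}$ is an $R$-matrix with limit $\kappa$. Any $R$-matrix with limit $\kappa$ preserves total weight.
\end{lemma}
\begin{proof}
Extend $\chi$ to a bicharacter of the free abelian group on the basis. Let $\Gamma$ be the quotient by the elements $\alpha$ with $\chi(\alpha,\cdot)=\chi(\cdot,\alpha)=1$. Putting $z=0$ in \eqref{eq:YB} shows that $R(w)$ commutes with $\chi(a,\cdot)\otimes\chi(a,\cdot)$ for each $a$. Putting $w=0$ shows the same for $\chi(\cdot,a)$. So $R(z)$ preserves total degree in $\Gamma$. This also proves the last assertion.

Let $f$ be a bicharacter of $\Gamma$, regarded as a diagonal operator. Conjugation by $f_{12}f_{13}f_{23}$ replaces $\check R$ by $f\check Rf^{-1}$ in both positions of \eqref{eq:YBbraid}. Hence $f_{21}R(z)f^{-1}$ is an $R$-matrix; this is Reshetikhin's twist \cite{Re}.

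The group $G$ generated by the $\chi_{aa}$ and $\chi_{ab}\chi_{ba}$ is free abelian. Choose a homomorphism $\log\colon G\to\bC$ inverse to $\exp$, and let $A$ be the $\bQ$-span of its image. Then $\exp$ is injective on $A$. Put
\[
(\alpha,\beta)=-\tfrac12\log\bigl(\chi(\alpha,\beta)\chi(\beta,\alpha)\bigr).
\]
The bicharacter $\chi(\alpha,\beta)e^{(\alpha,\beta)}$ is alternating. Since $\Gamma$ is a sum of cyclic groups, it equals $f(\alpha,\beta)/f(\beta,\alpha)$ for some bicharacter $f$. Take this $f$, and let $\Lambda$ be the quotient of $\Gamma$ by the radical of the form.
\end{proof}

\subsection{Quantised enveloping algebras}\label{ssec:qea}
Take an indecomposable Cartan matrix $(a_{ij})_{i,j\in J}$ of finite or affine type, with symmetrising integers $d_i$, and $q\in\bC^\times$ not a root of unity. Let $U$ be the quantised enveloping algebra, with generators $E_i,F_i,K_i^{\pm1}$ and no scaling element. We rescale the $F_i$ so that
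\[
[E_i,F_j]=\delta_{ij}(K_i^{-1}-K_i).
\]
The coproduct is $\Delta E_i=E_i\otimes1+K_i\otimes E_i$ and $\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i$. The adjoint action on the operators on a module is
\[
\ad(E_i)X=E_iX-K_iXK_i^{-1}E_i,\qquad \ad(F_i)X=(F_iX-XF_i)K_i .
\]

For $\nu\in\bN^J$ let $U_\nu^\pm$ be spanned by the monomials of multidegree $\nu$ in the $E_i$, respectively the $F_i$. The standard pairing between them is nondegenerate; see \cite[\S33.1]{Lu} for generic $q$, and \cite{Ro}, \cite[Chapter~16]{HS} for $q$ not a root of unity. Its canonical elements $\Theta_\nu\in U^+_\nu\otimes U^-_\nu$ are the components of the \emph{quasi-$R$-matrix} $\Theta$. We use the following properties \cite[Chapter~4]{Lu}, \cite[Chapter~7]{Ja}.
\begin{enumerate}
\item[(Q1)] $\Theta_0=1\otimes1$, and the component at the simple root $i$ is $E_i\otimes F_i$. The expression for $\Theta_\nu$ only depends on the subdiagram supporting $\nu$. It is unchanged by $E_i\mapsto cE_i$, $F_i\mapsto c^{-1}F_i$.
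\item[(Q2)] Put $\Theta^\pm_{13}=\sum_\nu(\Theta_\nu)_{13}\,(1\otimes\prod_iK_i^{\pm\nu_i}\otimes1)$. Then, in each multidegree of the first and third factors,
\[
\Theta_{12}\Theta^-_{13}\Theta_{23}=\Theta_{23}\Theta^+_{13}\Theta_{12}.
\]
\item[(Q3)] The universal $R$-matrix $\Theta\kappa$ intertwines $\Delta$ with the opposite coproduct.
\end{enumerate}
For a decomposable Cartan matrix we allow a different $q$ for each component, and $\Theta$ is the product over the components. The three properties still hold.

\section{Chevalley systems}\label{sec:systems}
In this section $V$ is a weighted space.

\begin{defn}
A \emph{Chevalley system} $J$ on $V$ is a finite family $(\alpha_j,E_j,F_j)_{j\in J}$, where $\alpha_j\in\Lambda$ is nonzero and $E_j,F_j$ are operators of weights $\alpha_j,-\alpha_j$, such that
\[
[E_i,F_j]=\delta_{ij}(K_j^{-1}-K_j),\qquad K_j=K_{\alpha_j}.
\]
Its \emph{commutant} is the algebra of operators of weight zero which commute with all $E_j$ and $F_j$.
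\end{defn}

\subsection{Rank one}
\begin{lemma}\label{lem:rankone}
Let $(\alpha,E,F)$ be a Chevalley system with one element.
\begin{enumerate}
\item We have $(\alpha,\alpha)\ne0$, and $h(\mu)=2(\alpha,\mu)/(\alpha,\alpha)$ is an integer for every $\mu\in\Lambda$. The reflection $\mu\mapsto\mu-h(\mu)\alpha$ preserves the dimensions of the weight spaces.
\item If $X\ne0$ has weight $\beta$ and commutes with $F$, then $h(\beta)\le0$ and $\ad(E)^{1-h(\beta)}X=0$.
\item An operator of weight zero commutes with $E$ if and only if it commutes with $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $(\alpha,\alpha)=0$ then $K_\alpha$ commutes with $E$ and $F$. Taking the trace of $[E,F]$ on each eigenspace of $K_\alpha$ gives $K_\alpha^2=1$. So $\alpha$ is in the radical, a contradiction.

Therefore $q=e^{(\alpha,\alpha)/2}$ is not a root of unity, and $V$ is a finite dimensional $U_q(\mathfrak{sl}_2)$-module. The eigenvalues of $K_\alpha$ have the form $\pm q^m$. The sign is $+$ since $-1\notin\exp(A)$, and so $h$ is integer valued. Each $\bigoplus_kV_{\mu+k\alpha}$ is a submodule whose summands are the eigenspaces of $K_\alpha$. This gives (1).

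In (2), $X$ is a lowest weight vector for the adjoint action on the finite dimensional space $\End(V)$, and the claim follows. For (3), apply (2) to $(\alpha,E,F)$ and to the Chevalley system $(-\alpha,F,E)$.
\end{proof}

\subsection{The Cartan matrix}
Let $h_i$ be the function $h$ attached to $\alpha_i$, and put $a_{ij}=h_i(\alpha_j)$.

\begin{prop}\label{prop:cartan}
For a Chevalley system $J$, the matrix $(a_{ij})$ is a Cartan matrix whose components are of finite or affine type, and $V$ is a type~$1$ module for the corresponding algebra $U$. The $\alpha_j$ are distinct, and $|J|\le2\rk\Lambda$. On an affine component there is a relation $\sum c_jh_j=0$ with all $c_j>0$.
\end{prop}
\begin{proof}
Let $i\ne j$. The operator $E_j$ is nonzero and commutes with $F_i$. By Lemma~\ref{lem:rankone}, $a_{ij}\le0$ and the quantum Serre relation for $E_i,E_j$ holds. In particular $\alpha_i\ne\alpha_j$. The relation for $F_i,F_j$ follows by symmetry. Clearly $a_{ij}=0$ if and only if $a_{ji}=0$. On each component the $(\alpha_i,\alpha_i)$ are positive rational multiples of each other, so $(\alpha_i,\alpha_i)=2d_i\hbar$ for some nonzero $\hbar\in A$. With $q=e^\hbar$ we have $K_i=q^{d_ih_i}$. So $V$ is a type~$1$ module for the quantised enveloping algebra of $(a_{ij})$.

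On $\Hom(\Lambda,\bR)$ define the positive definite form
\[
B(x,y)=\sum_\mu\dim V_\mu\;x(\mu)\,y(\mu).
\]
By Lemma~\ref{lem:rankone}(1) it is invariant under the reflections $x\mapsto x-x(\alpha_i)h_i$. Hence $a_{ji}=2B(h_j,h_i)/B(h_i,h_i)$. So $(a_{ij})$ has a positive semidefinite symmetrisation, and each component is of finite or affine type \cite[Chapter~4]{Kac}. The positive null vector of an affine component gives the relation among the $h_j$. Finally, the components span mutually orthogonal subspaces, and a component with $k$ nodes spans a subspace of dimension at least $\max(k-1,1)$. This gives the bound on $|J|$.
\end{proof}

\subsection{The \texorpdfstring{$R$}{R}-matrix of a system}
Let $\Phi(z)$ be a series which preserves total weight. It is a sum of terms $z^nX\otimes X'$, where $X$ has some weight $\alpha$ and $X'$ has weight $-\alpha$. Define $\Phi^\pm_{13}(z)$ by replacing each such term by $z^nX\otimes K_\alpha^{\pm1}\otimes X'$. Put
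\[
Y(\Phi)=\Phi_{12}(z)\Phi^-_{13}(zw)\Phi_{23}(w)-\Phi_{23}(w)\Phi^+_{13}(zw)\Phi_{12}(z).
\]
We have $\kappa_{12}\Phi_{13}\kappa_{12}^{-1}=\Phi_{13}^-$ and $\kappa_{23}\Phi_{13}\kappa_{23}^{-1}=\Phi^+_{13}$. Also $\kappa_{12}\kappa_{13}$ commutes with $\Phi_{23}$, and $\kappa_{23}\kappa_{13}$ commutes with $\Phi_{12}$. Moving every $\kappa$ to the right in \eqref{eq:YB}, we see that
\begin{equation}\label{eq:Y}
\Phi(z)\kappa\text{ satisfies \eqref{eq:YB}}\iff Y(\Phi)=0 .
\end{equation}

Give each node of a Chevalley system $J$ an integer \emph{degree} $s_j\ge1$, and put $s(\nu)=\sum_j\nu_js_j$. By Proposition~\ref{prop:cartan} we can define on $V\otimes V$ the series
\[
\Theta^J(z)=\sum_{\nu\in\bN^J}z^{s(\nu)}\Theta_\nu .
\]
By (Q2), $Y(\Theta^J)=0$. Let $N(z)$ be any series whose legs are in the commutant. These legs commute with the legs of $\Theta^J$ and with all $K_\alpha$. Therefore
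\begin{equation}\label{eq:factor}
Y(\Theta^JN)=T\cdot Y(N),\qquad T=\Theta^J_{12}(z)\,\Theta^{J,-}_{13}(zw)\,\Theta^J_{23}(w).
\end{equation}
The legs of $N$ have weight zero, so $Y(N)=0$ is just the Yang--Baxter equation for $N$.

\section{The Yang--Baxter equation}\label{sec:YB}

\subsection{Main theorem}
\begin{thm}\label{thm:main}
Let $V$ be a weighted space. The $R$-matrices on $V$ with limit $\kappa$ are precisely the products
\begin{equation}\label{eq:main}
R(z)=\Theta^J(z)\,N(z)\,\kappa ,
\end{equation}
where $J$ is a Chevalley system with degrees $s_j\ge1$, and $N(z)$ is an $R$-matrix with $N(0)=1$ whose legs lie in the commutant of $J$.

These data are unique up to relabelling and the rescalings $E_j\mapsto cE_j$, $F_j\mapsto c^{-1}F_j$. The nodes of degree at most $n$, and $N(z)$ modulo $z^{n+1}$, only depend on $R(z)$ modulo $z^{n+1}$.
\end{thm}

Every such product is an $R$-matrix, by \eqref{eq:Y} and \eqref{eq:factor}. The next three subsections prove that every $R$-matrix has this form, and \S\ref{ssec:unique} proves uniqueness.

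\subsection{The induction}
Write $R(z)=\Phi(z)\kappa$. Then $\Phi(0)=1$, $\Phi$ preserves total weight, and $Y(\Phi)=0$. We prove by induction on $n$:
\begin{itemize}
\item[$(H_n)$] There is a Chevalley system $J$ with degrees at most $n$, and a polynomial $N(z)=1+N_1z+\dots+N_nz^n$ with legs in its commutant, such that $\Phi\equiv\Theta^JN$ modulo $z^{n+1}$.
\end{itemize}
For $n=0$ take $J$ empty. Let $n\ge1$, and take $J$ and $N$ from $(H_{n-1})$. Put $\Psi=\Theta^JN$, and define $r$ by
\begin{equation}\label{eq:r}
\Phi(z)\equiv\Psi(z)+z^nr\pmod{z^{n+1}}.
\end{equation}
Then $r=\sum_\alpha r^\alpha$, where $r^\alpha$ has first legs of weight $\alpha$ and second legs of weight $-\alpha$.

Work modulo the ideal $(z^{n+1},w^{n+1})$. Substituting \eqref{eq:r} in $Y(\Phi)=0$, and using $\Psi(0)=1$ and \eqref{eq:factor}, gives
\begin{multline}\label{eq:master}
0=T\cdot Y(N)+z^n[r_{12},\Psi_{23}(w)]+w^n[\Psi_{12}(z),r_{23}]\\
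+z^nw^n\bigl([r_{12},r_{23}]+r^-_{13}-r^+_{13}\bigr).
\end{multline}
Since $T$ is invertible, $Y(N)$ lies in the ideal $(z^n,w^n)$. Write
\[
Y(N)=z^n\xi(w)+w^n\eta(z)+z^nw^n\zeta ,
\]
where $\xi$ and $\eta$ are polynomials of degree less than $n$, and $\zeta$ is constant. All three have weight zero in each of the three tensor factors. As $T$ reduces to $\Theta^J_{23}(w)$ at $z=0$ and to $\Theta^J_{12}(z)$ at $w=0$, equation \eqref{eq:master} gives
\begin{align}
\Theta^J_{23}(w)\,\xi(w)+[r_{12},\Psi_{23}(w)]&\equiv0\pmod{w^n},\label{eq:left}\\
\Theta^J_{12}(z)\,\eta(z)+[\Psi_{12}(z),r_{23}]&\equiv0\pmod{z^n}.\label{eq:right}
\end{align}
Note that all the degrees $s_j$ are less than $n$, so these congruences see every node of $J$.

\subsection{The term of weight zero}
We claim that the legs of $r^0$ lie in the commutant of $J$. Take the part of \eqref{eq:left} which has weight zero in the first factor, and rearrange it as
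\[
(\Theta^J_{23})^{-1}[r^0_{12},\Theta^J_{23}]\equiv-\bigl(\xi+[r^0_{12},N_{23}]\bigr)N_{23}^{-1}\pmod{w^n}.
\]
The right hand side has weight zero in the third factor. Suppose that some $E_j$ fails to commute with the second legs of $r^0$, and let $k$ be the least degree of such a node. By (Q1), the left hand side is
\[
w^k\sum_{s_j=k}\bigl[r^0_{12},\,1\otimes E_j\otimes F_j\bigr]+O(w^{k+1}).
\]
The summands have distinct nonzero weights $-\alpha_j$ in the third factor, and at least one of them is nonzero. This is a contradiction, as $k<n$.

So the second legs of $r^0$ commute with all $E_j$, and hence with all $F_j$ by Lemma~\ref{lem:rankone}(3). In the same way \eqref{eq:right} shows that the first legs commute with all $F_j$, and hence with all $E_j$. This proves the claim.

Now replace $N$ by $N+z^nr^0$, and $r$ by $r-r^0$. The legs of $N$ are still in the commutant and \eqref{eq:r} still holds. So \eqref{eq:master}--\eqref{eq:right} hold for the new $N$, $\Psi$ and $r$, and now $r^0=0$.

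\subsection{The terms of nonzero weight}
The part of \eqref{eq:left} of weight zero in the first factor now says that $\xi=0$. Similarly $\eta=0$. Thus
\[
[r_{12},\Psi_{23}(w)]\equiv0\pmod{w^n},\qquad[\Psi_{12}(z),r_{23}]\equiv0\pmod{z^n}.
\]
By (Q1), the coefficient of $w^k$ in $\Psi(w)$ is
\begin{equation}\label{eq:coefficient}
\sum_{s_j=k}E_j\otimes F_j+N_k+\cdots .
\end{equation}
The omitted terms are sums of products of operators $E_i\otimes1$, $1\otimes F_i$ and $N_l$, with $s_i<k$ and $l<k$. The displayed terms have distinct weights in each factor. So, by induction on $k$:
\begin{enumerate}
\item[(a)] the second legs of $r$ commute with all $E_j$, and with the first legs of $N_k$ for $k<n$;
\item[(b)] the first legs of $r$ commute with all $F_j$, and with the second legs of $N_k$ for $k<n$.
\end{enumerate}
Using \eqref{eq:coefficient} with $k=n$, the coefficient of $z^nw^n$ in \eqref{eq:master} becomes
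\[
\zeta+[r_{12},(N_n)_{23}]+[(N_n)_{12},r_{23}]+[r_{12},r_{23}]+r^-_{13}-r^+_{13}=0 .
\]
Separate this according to whether the weights in the first and third factors vanish. We obtain
\[
[r_{12},(N_n)_{23}]=0,\qquad[(N_n)_{12},r_{23}]=0,\qquad[r_{12},r_{23}]=r^+_{13}-r^-_{13}.
\]
The first two equations extend (a) and (b) to $k=n$.

Write $r=\sum_{a\in J'}E_a\otimes F_a$, where $E_a$ has weight $\alpha_a\ne0$, $F_a$ has weight $-\alpha_a$, and both families are linearly independent. The third equation reads
\[
\sum_{a,b}E_a\otimes[F_a,E_b]\otimes F_b=\sum_aE_a\otimes(K_{\alpha_a}-K_{\alpha_a}^{-1})\otimes F_a .
\]
Therefore $[E_b,F_a]=\delta_{ab}(K_{\alpha_a}^{-1}-K_{\alpha_a})$. Together with (a) and (b), this says that $J\sqcup J'$ is a Chevalley system. By (a), (b) and Lemma~\ref{lem:rankone}(3), the legs of $N$ lie in its commutant.

Give the new nodes degree $n$. By (Q1), $\Theta^{J\sqcup J'}\equiv\Theta^J+z^nr$ modulo $z^{n+1}$. This proves $(H_n)$.

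The induction only adds nodes to $J$ and terms to $N$. By Proposition~\ref{prop:cartan} there are at most $2\rk\Lambda$ nodes, so $J$ is eventually constant. In the limit we obtain \eqref{eq:main}, with the legs of $N$ in the commutant. Finally $Y(N)=0$ by \eqref{eq:factor}, so $N$ is an $R$-matrix.

\subsection{Proof of uniqueness}\label{ssec:unique}
Suppose that the nodes of degree less than $n$, and $N$ modulo $z^n$, are known. By \eqref{eq:coefficient}, the coefficient $R_n$ then determines $\sum_{s_j=n}E_j\otimes F_j+N_n$. The $\alpha_j$ are distinct and nonzero, so separating weights recovers $N_n$ and each $E_j\otimes F_j$. By (Q1), rescaling does not change $\Theta^J$. This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Irreducible solutions}
Call $V$ \emph{simple} for $J$ if it has no nonzero proper graded subspace stable under the $E_j$ and $F_j$. In this case $N(z)$ is a scalar, by Schur's lemma.

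\begin{cor}
Let $R(z)$ have limit $\kappa$. Suppose that its legs act irreducibly on $V$, and that some weight space is one dimensional. Then $V$ is simple for $J$, and $R(z)$ is a scalar multiple of the universal $R$-matrix $\Theta^J(z)\kappa$.
\end{cor}
\begin{proof}
The legs of $N$ act on the one dimensional weight space by scalars. The corresponding common eigenspace in $V$ is graded and stable under the $E_j$, the $F_j$ and the legs of $N$. So it is stable under the legs of $R$, and equals $V$. Hence $N$ is a scalar. A graded subspace stable under the $E_j$ and $F_j$ is then stable under the legs of $R$.
\end{proof}

The next statement is well known for universal $R$-matrices. We include a short proof.

\begin{cor}\label{cor:rational}
If $V$ is simple for $J$ and all components of $J$ are affine, then $R(z)$ is a scalar series times a rational function $\bar R(z)$, and $\bar R_{21}(z^{-1})\bar R(z)$ is a scalar.
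\end{cor}
\begin{proof}
Let $X(z)$ be a nonzero Laurent series which preserves total weight and commutes with the operators
\[
z^{s_j}E_j\otimes1+K_j\otimes E_j,\qquad z^{-s_j}F_j\otimes K_j^{-1}+1\otimes F_j .
\]
Its lowest coefficient $X_0$ commutes with $K_j\otimes E_j$ and with $F_j\otimes K_j^{-1}$. So a nonzero second leg $Z$ of $X_0$, of weight $\beta$, is killed by every $\ad(E_j)$. Hence $h_j(\beta)\ge0$ for all $j$. By the last statement of Proposition~\ref{prop:cartan}, $h_j(\beta)=0$ for all $j$. Therefore $Z$ commutes with all $E_j$ and $F_j$, and is a scalar because $V$ is simple. The first legs of $X_0$ then have weight zero and commute with the $F_j$, so they are scalars too. Subtracting and repeating, we find that $X(z)$ is a scalar series.

By (Q3), $R(z)$ solves the linear equations over $\bC(z)$ which intertwine these operators with their opposite versions. We have just shown that the space of weight preserving solutions is one dimensional. So it is spanned by a rational $\bar R(z)$. The product $\bar R_{21}(z^{-1})\bar R(z)$ is a series of the kind $X(z)$, and so is a scalar.
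\end{proof}

\section{Baxterisation}\label{sec:bax}
Let $\fg$ be a semisimple Lie algebra with set of nodes $J_0$, and let $q=e^\hbar$ not be a root of unity. Let $V$ be a finite dimensional type~$1$ module for $U_q(\fg)$ on which no simple factor of $\fg$ acts trivially. Multiplying the standard form on the weights by $\hbar$ makes $V$ a weighted space, and the generators of $U_q(\fg)$ form a Chevalley system $J_0$. The braiding is $P\Theta^{J_0}\kappa$, where $\Theta^{J_0}=\sum_\nu\Theta_\nu$ is a finite sum.

\begin{defn}
A \emph{Baxterisation} of $V$ is an $R$-matrix with limit $\Theta^{J_0}\kappa$. It is \emph{trivial} if it equals $\Theta^{J_0}N(z)\kappa$, where the legs of $N$ are $U_q(\fg)$-module endomorphisms of $V$.
\end{defn}
The inverse braiding needs no separate treatment, since $R_{21}(z)^{-1}$ is an $R$-matrix whenever $R(z)$ is.

\subsection{Affine extensions}
\begin{lemma}\label{lem:extend}
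Let $J\supseteq J_0$ be a Chevalley system on $V$. Each component of $J$ is either a component of $J_0$, or an affine diagram with exactly one node outside $J_0$. In particular, if $\fg$ is simple and $J\ne J_0$, then $J=J_0\sqcup\{0\}$ is a connected affine diagram.
\end{lemma}
\begin{proof}
The $\alpha_i$, $i\in J_0$, form a basis of $\Lambda\otimes\bQ$. So the Cartan matrix of $J$ has rank $|J_0|$, and the number of affine components is $|J|-|J_0|$. Each of them has a node outside $J_0$, and this accounts for all such nodes.
\end{proof}

For such a system give the nodes of $J_0$ degree zero and the other nodes positive degrees. Then $\Theta^J(z)$ is still a well defined series on $V\otimes V$. Indeed, $\Theta_\nu$ acts as zero unless $\sum\nu_j\alpha_j$ is a difference of weights of $V$, and this leaves finitely many $\nu$ for each value of $s(\nu)$.

\begin{thm}\label{thm:bax}
The Baxterisations of $V$ are precisely the products $\Theta^J(z)N(z)\kappa$, where $J\supseteq J_0$ is a Chevalley system with $s_i=0$ for $i\in J_0$ and $s_j\ge1$ for $j\notin J_0$, and $N(z)$ is an $R$-matrix with $N(0)=1$ whose legs lie in the commutant of $J$. These data are unique up to relabelling and rescaling the new nodes.

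In particular, for simple $\fg$, the module $V$ has a non-trivial Baxterisation if and only if it extends to a module for a quantum affine algebra, twisted or untwisted, whose diagram is that of $\fg$ with one node added.
\end{thm}
\begin{proof}
Let $R(z)$ be a Baxterisation, and put $z=0$ in \eqref{eq:YB}. Apart from the term $1\otimes1$, the first legs of $\Theta^{J_0}$ raise weights. So the block $V_\mu\to V_\mu$ in the first factor says that $R(w)$ commutes with $K_\mu^{-1}\otimes K_\mu^{-1}$. Hence $R(z)$ preserves total weight.

Let $\hgt$ be the integer valued additive function on $\Lambda$ with $\hgt(\alpha_i)=2$ for $i\in J_0$. Let $m\ge2$ be its largest value on a difference of two weights of $V$, and put $M=3m$. Let $D(z)$ act on $V_\mu$ by $z^{\hgt\mu}$, and define
\[
\widetilde R(z)=(D(z)\otimes1)\,R(z^M)\,(D(z)^{-1}\otimes1).
\]
A term of $R_n$ whose first leg has weight $\alpha$ contributes to $\widetilde R$ in degree $Mn+\hgt\alpha$. So $\widetilde R$ is a power series with limit $\kappa$. It satisfies \eqref{eq:YB}, as one sees by conjugating the equation for $R$ by $D(zw)\otimes D(w)\otimes1$.

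Apply Theorem~\ref{thm:main} to $\widetilde R$, obtaining a system $J$ with degrees $\tilde s_j$ and a series $\widetilde N$. Modulo $z^{2m}$, $\widetilde R$ agrees with the $R$-matrix of the system $J_0$ with all degrees equal to $2$. By uniqueness, the nodes of $J$ of degree less than $2m$ are exactly those of $J_0$.

In $\widetilde R$, the degree of each term is congruent modulo $M$ to the height of its first leg. This property is preserved by sums and products. By the induction in \S\ref{ssec:unique}, it follows that $\tilde s_j\equiv\hgt\alpha_j$ modulo $M$, and that $\widetilde N(z)=N(z^M)$ for some series $N$. Put $s_j=(\tilde s_j-\hgt\alpha_j)/M$. This is zero on $J_0$. It is a positive integer for the other nodes, since for these $\tilde s_j\ge2m>\hgt\alpha_j$. Undoing the conjugation gives $R(z)=\Theta^J(z)N(z)\kappa$.

Conversely, the same change of gradation turns any such product into one of the form \eqref{eq:main}. So it is an $R$-matrix, and it determines its data. The last statement follows from Lemma~\ref{lem:extend}.
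\end{proof}

By the same change of gradation, Corollary~\ref{cor:rational} applies to Baxterisations. So, for simple $\fg$, every non-trivial Baxterisation of an irreducible module is rational and unitary up to a scalar.

\subsection{Other fibre functors}
Let $\mathcal C$ be the category of summands of direct sums of tensor powers of $V$, with braiding $c$. Its simple objects are the $V(\lambda)$ with $\lambda\in\Lambda$ dominant, and it is rigid. A \emph{fibre functor} is a faithful linear monoidal functor $\mathcal F$ from $\mathcal C$ to finite dimensional vector spaces. The braid matrix $\mathcal F(c_{V,V})$ need not be triangular, and $\mathcal F$ need not preserve dimensions.

\begin{prop}\label{prop:fibre}
Every power series solution $\check R(z)$ of \eqref{eq:YBbraid} on $\mathcal F(V)$ with $\check R(0)=\mathcal F(c_{V,V})$ is the image under $\mathcal F$ of a Baxterisation of $V$, written in braid form.
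\end{prop}
\begin{proof}
Put $W=V\otimes V$ and let $Z$ be a coefficient of $\check R(z)$. Putting $z=0$, and then $w=0$, in \eqref{eq:YBbraid} shows that $Z$ is natural with respect to $\mathcal F(c_{V,W})$ and $\mathcal F(c_{W,V})$. So $1\otimes Z$ commutes with $\mathcal F(c_{W,X}c_{X,W})$ for every object $X$ of $\mathcal C$.

By duality, $c_{W,X}c_{X,W}$ gives a morphism $X^*\otimes X\to W\otimes W^*$. Let $\mathcal E$ be the subalgebra of $W\otimes W^*$ generated by the images of these morphisms. Then $Z$ commutes with $\mathcal F(\mathcal E)\subset\End\mathcal F(W)$.

We compute $\mathcal E$ using the forgetful functor. It is an $\ad$-stable subalgebra of the image of $U_q(\fg)$ in $\End(W)$. For $X=V(\lambda)$, the matrix entry of the double braiding at the highest weight vector of $X$ is $K_\lambda^{-2}$. These operators separate the weights of $W$, so $\mathcal E$ contains every $K_\alpha$. Applying $\ad(E_i)$ and $\ad(F_i)$ to $K_i$ shows that it contains $E_i$ and $F_i$. Hence $\mathcal E$ is the whole image of $U_q(\fg)$. That is, $\mathcal E=\bigoplus V(\lambda)\otimes V(\lambda)^*$, summed over the distinct constituents of $W$ and embedded diagonally.

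It follows that the commutant of $\mathcal F(\mathcal E)$ is $\mathcal F(\End_{\mathcal C}W)$. So $\check R(z)$ is the image of a series with coefficients in $\End_{\mathcal C}W$. This series satisfies \eqref{eq:YBbraid} because $\mathcal F$ is faithful.
\end{proof}

\section{Specialisations}\label{sec:exc}
Now let $\fg$ be of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$, with the Bourbaki numbering. The affine diagrams obtained by adding one node are the untwisted diagram, together with $D_4^{(3)}$ for $G_2$ and $E_6^{(2)}$ for $F_4$. We call a module for one of these algebras \emph{$\fg$-irreducible} if its restriction to $U_q(\fg)$ is irreducible.

\subsection{Modules for quantum affine algebras}
We use the following known facts about finite dimensional type~$1$ modules.
\begin{enumerate}
\item[(A1)] Simple modules are classified by their Drinfeld polynomials. Each has a highest weight, of multiplicity one. Those whose highest weight is a given fundamental weight are the \emph{fundamental modules}; they differ from one another only by rescaling $E_0$ and $F_0$ \cite{CP1,CP3}.
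\item[(A2)] A simple module of highest weight $\lambda$ is a quotient of a tensor product of fundamental modules whose highest weights add up to $\lambda$ \cite{Ch,Ka}.
\item[(A3)] In the untwisted case let $J'$ be a connected subdiagram of $J_0$. In a simple module of highest weight $\lambda$, the weight spaces $\lambda-\sum_{i\in J'}n_i\alpha_i$ form the simple module, for the quantum affine algebra of $J'$, with the restricted Drinfeld polynomials \cite{CP2}. In type $A$ every irreducible module extends to the quantum affine algebra \cite{Ji2}. In type $A_1$ the Drinfeld polynomials of these extensions are the $q$-strings \cite{CP1}.
\item[(A4)] The restrictions to $U_q(\fg)$ of the Kirillov--Reshetikhin modules are given by the fermionic formula \cite{HKOTT,He1,He2}. In particular:
\begin{itemize}
\item The only $\fg$-irreducible fundamental modules are the untwisted ones of dimension $7$ for $G_2$, $26$ for $F_4$, $27$ for $E_6$ and $56$ for $E_7$.
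\item The untwisted Kirillov--Reshetikhin modules of highest weight $2\omega_1$ for $G_2$, and $2\omega_4$ for $F_4$, have dimensions $34$ and $377$. They are not $\fg$-irreducible.
\item The fundamental module with the highest weight of $L$ restricts to $L\oplus I$ in the untwisted case. It has dimension $29$ for $D_4^{(3)}$ and $79$ for $E_6^{(2)}$.
\end{itemize}
\end{enumerate}

\subsection{The adjoint representation}
\begin{thm}
Every Baxterisation of $L$ is a scalar multiple of the constant one. Every non-trivial Baxterisation of $L\oplus I$ is obtained from the universal $R$-matrix of the untwisted fundamental module by multiplying by a scalar series, substituting $z\mapsto z^s$, and conjugating by $g\otimes g$ for a $U_q(\fg)$-module automorphism $g$ of $L\oplus I$.

In particular, this describes the specialisation to $\fg$ of the $R$-matrix of \cite{WZ}.
\end{thm}
\begin{proof}
Let $V$ be $L$ or $L\oplus I$, with a non-trivial Baxterisation. By Theorem~\ref{thm:bax}, $V$ is a module for a quantum affine algebra. The highest weight of $L$ is fundamental, so by (A1) some composition factor of $V$ is a fundamental module with this highest weight. By (A4), comparing dimensions shows that the algebra is untwisted and that $V=L\oplus I$ is this module. So $V$ is simple and $N(z)$ is a scalar. Rescaling $E_0$ and $F_0$ does not change $\Theta^J$. The only remaining choices are the degree $s_0$ and the identification of the module with $L\oplus I$.

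By \cite[Theorem~8.1]{WZ}, the solution given there is a Baxterisation of $L\oplus I$. The ratio of its eigenvalues on two of the summands of $L\otimes L$ depends on the spectral parameter \cite[\S8.6]{WZ}, so it is not trivial.
\end{proof}

\subsection{Irreducible modules}
\begin{thm}\label{thm:list}
The irreducible module $V(\lambda)$, $\lambda\ne0$, has a non-trivial Baxterisation if and only if $\lambda$ appears in the following table, where $a,b\ge0$.
\[
\begin{array}{c|ccccc}
\fg & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
\lambda & \omega_1 & \omega_4 & a\omega_1+b\omega_6 & a\omega_7 & \text{none}
\end{array}
\]
\end{thm}

By Theorem~\ref{thm:bax} we have to decide when $V(\lambda)$ extends to a quantum affine algebra.

\begin{lemma}\label{lem:heredity}
Let $W_1,W_2,W_3$ be modules for a quantum affine algebra, with highest weights $\lambda_1,\lambda_2,\lambda_3$ of multiplicity one. Let $\varphi\colon W_1\otimes W_2\otimes W_3\to V$ be a nonzero module map, where $V$ is $\fg$-irreducible with highest weight $\lambda_1+\lambda_2+\lambda_3$. Then $W_2$ has a $\fg$-irreducible quotient of highest weight $\lambda_2$.
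\end{lemma}
\begin{proof}
The set $W_2'$ of all $y$ with $\varphi(W_1\otimes y\otimes W_3)=0$ is a proper submodule of $W_2$. Indeed, it is the kernel of the module map obtained from $\varphi$ by duality.

Let $y$ be a weight vector whose image in $W_2/W_2'$ is nonzero and is killed by all $E_i$, $i\in J_0$. Choose weight vectors $x,x'$ with $v=\varphi(x\otimes y\otimes x')\ne0$, such that the sum of their weights is maximal. Then $E_iv=0$ for all $i\in J_0$, so $v$ has weight $\lambda_1+\lambda_2+\lambda_3$. This forces $y$ to have weight $\lambda_2$. So $W_2/W_2'$ has only one highest weight line for $U_q(\fg)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Suppose that $V(\lambda)$ extends, and write it as a quotient as in (A2). By Lemma~\ref{lem:heredity}, each fundamental factor is $\fg$-irreducible. By (A4), the algebra is untwisted and $\lambda$ is supported on the nodes in the table.

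For $G_2$ and $F_4$ suppose that there are at least two factors, and let $W_2$ be the product of the first two. The lemma gives a $\fg$-irreducible module of highest weight $2\omega_1$, respectively $2\omega_4$. By (A3), applied to this one node, its Drinfeld polynomial is a $q$-string. So it is a Kirillov--Reshetikhin module, which contradicts (A4).

Conversely, the modules listed for $G_2$ and $F_4$ extend, by (A4). For $E_6$ let $J'=\{1,3,4,5,6\}$, and for $E_7$ let $J'=\{7\}$; both are of type $A$. Let $V$ be the simple untwisted module of highest weight $\lambda$ whose Drinfeld polynomials on $J'$ are those of an extension of the irreducible module in type $A$. By (A3), the weight space of $V$ of weight $\lambda-\beta$ lies in $V(\lambda)\subset V$ whenever $\beta$ is supported on $J'$.

Suppose that $V\ne V(\lambda)$. Then $V(\lambda)$ is not stable under one of $E_0$ and $F_0K_0$. Under the adjoint action of $U_q(\fg)$, each of these operators generates a copy of $L$. So $V/V(\lambda)$ has a constituent in common with $L\otimes V(\lambda)$. Its highest weight is $\lambda-\beta$ for a positive root $\beta$. Since $\lambda-\beta$ is dominant, $h_i(\beta)\le0$ at every node other than $1,6$ for $E_6$, and at every node other than $7$ for $E_7$. The only such positive roots are $\alpha_1$, $\alpha_6$ and $\alpha_1+\alpha_3+\alpha_4+\alpha_5+\alpha_6$ for $E_6$, and $\alpha_7$ for $E_7$. All are supported on $J'$, which is a contradiction.
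\end{proof}

\end{document}
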